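\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=25mm]{geometry}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathbb C}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GU}{\mathrm{GU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GO}{\mathrm O}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\St}{\mathsf{St}}
\newcommand{\supp}{\mathsf{supp}}
\newcommand{\rank}{\mathsf{rank}}
\newcommand{\im}{\mathrm{Im}}
\newcommand{\vv}{\mathbf v}
\newcommand{\zz}{\mathsf z}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[Optimal character estimates]{Optimal character estimates for finite classical groups and a robust Thompson conjecture}
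\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Larsen and Tiep found an approximate formula for the value of a character of level $O(\sqrt N)$ at an element of small support in an $N$-dimensional linear, unitary, or odd-characteristic orthogonal group. We prove such a formula for all finite classical groups in all characteristics, with the optimal range, which is linear in $N$, and the optimal error term. We deduce uniform character bounds with asymptotically optimal exponent for elements of support $o(N)$, and for all elements of general linear and unitary groups. As an application, we prove a corrected form of Shalev's robust version of Thompson's conjecture for all classical groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be one of $\GL_N(q)$, $\GU_N(q)$, $\Sp_N(q)$, $\GO^\pm_N(q)$, where $N$ is even in the last case if $q$ is even, and let $G'=[G,G]$. The natural module $V$ has dimension $N$ over $\E$, which is $\F_{q^2}$ in the unitary case and $\F_q$ otherwise. For $g\in G$, write $e(g)$ for the largest dimension of an eigenspace over $\overline\F_q$. The \emph{support} of $g$ is $\supp(g)=N-e(g)$. If it is less than $N/2$, the largest eigenspace is unique and belongs to the \emph{primary eigenvalue} $\lambda$ of $g$, and the scalar $\lambda$ lies in $G$.

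In a finite group $H$, the number of pairs in $x^H\times y^H$ with product $g$ is
\begin{equation}\label{frob}
\frac{|x^H||y^H|}{|H|}\sum_{\chi\in\Irr(H)}\frac{\chi(x)\chi(y)\bar\chi(g)}{\chi(1)}.
\end{equation}
For classical groups this sum is hardest to control when $g$ has small support, and then one wants the ratios $\chi(g)/\chi(1)$ themselves, not just bounds. Larsen and Tiep \cite[Theorems A, B]{LT} proved that for $\chi$ of level $j$ and $g$ of support $m$ the ratio is close to a root of unity times $q^{-mj}$. Their relative error is
\begin{itemize}
\item $q^{-N/2}$ for linear and unitary groups, if $N\ge\max(3j^2+j+2m+10,\,2j^2+4m+5)$;
\item $q^{-N/4}$ for orthogonal groups with $q$ odd, if $N\ge 8j^2+4j+\max(4m,2j)+2$.
\end{itemize}
They remark that odd-characteristic symplectic groups can be handled similarly. For transvections in $\GL_N(q)$, see also Gurevich and Howe \cite{GH2}. Our first aim is to find the true range and error term, for every classical group.

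We define level as in \cite{GLT1,GLT2}. Put $d(g)=\dim\ker(g-1)$ and
$$\tau(g)=q^{d(g)},\qquad \zeta(g)=(-1)^N(-q)^{d(g)}.$$
The \emph{basic Weil characters} of $G$ are $\tau$ in the linear and orthogonal cases, $\zeta$ in the unitary case, $\tau$ and $\zeta$ for $\Sp_N(q)$ with $q$ even, and the two reducible Weil characters of degree $q^{N/2}$ for $\Sp_N(q)$ with $q$ odd. Given $\chi\in\Irr(G)$, let $\Theta$ be a shortest product of basic Weil characters containing $\chi$. The \emph{true level} $j$ of $\chi$ is defined by $\Theta(1)=q^{Nj}$. It is an integer, except that half-integers occur for $\Sp_N(q)$ with $q$ odd. Set
$$\Delta=\Delta(m,j)=\begin{cases}N-2m-2j+2,& G\text{ linear or unitary},\\ N/2-m-2j+1,& G\text{ symplectic},\\ N/2-m-2j,& G\text{ orthogonal}.\end{cases}$$

\begin{theorema}\label{A}
Let $\chi\in\Irr(G)$ have true level $j>0$, and let $g\in G$ have support $m\ge1$. Suppose that $q^\Delta\ge32$, and let $\lambda$ be the primary eigenvalue of $g$. Then
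$$\Bigl|\frac{q^{mj}\chi(g)}{\chi(1)}-\gamma\Bigr|\le c_G\,q^{-\Delta},\qquad\text{where }\ \gamma=\frac{\chi(\lambda\cdot\mathrm{Id}_V)}{\chi(1)}\cdot\frac{\Theta(\lambda^{-1}g)}{|\Theta(\lambda^{-1}g)|}.$$
Here $c_G=8$ if $G$ is linear, and $c_G=4$ otherwise.
\end{theorema}

The second factor of $\gamma$ is $1$ for linear and orthogonal groups, $(-1)^{mj}$ for unitary groups, and a fourth root of unity for symplectic groups. Theorem~\ref{A} implies both estimates of \cite{LT}. Their hypotheses give $\Delta\ge N/2+7/2$ and $\Delta\ge N/4+3/2$ respectively, and in their range the level that they attach to orthogonal groups is the true level after extension to $\GO^\pm_N(q)$ and a linear twist \cite[\S10]{LT}.

The next result shows that the error term has the right order of magnitude, and that the approximation breaks down at $\Delta=0$.

\begin{theorema}\label{B}
There is an absolute constant $m_0$ with the following property. Let $G$ be $\GL_N(q)$, $\GU_N(q)$, $\Sp_N(q)$ or $\GO^+_N(q)$. Let $N$ and $m\ge m_0$ be even, let $j\ge2$ be an integer, and suppose $\Delta\ge0$. Then there are $\chi$ of true level $j$ and $g$ of support $m$ for which $\gamma=1$ and
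$$\frac{q^{mj}\chi(g)}{\chi(1)}\ge1+\frac{q^{-\Delta}}4.$$
\end{theorema}

Because the range of Theorem~\ref{A} is linear in $N$, it reaches all characters of degree up to a fixed power of $|G|$. Above that degree cruder arguments suffice, and we obtain bounds for all characters.

\begin{theorema}\label{C}
There is an absolute constant $K$ such that the following statements hold whenever $G'\le H\le G$, $\chi\in\Irr(H)$, $g\in H$, and $\mu=\supp(g)/N$.
\begin{enumerate}[\rm(i)]
\item $|\chi(g)|\le\chi(1)^{1-\mu+K\mu^2}$.
\item $|\chi(g)|\le\chi(1)^{K(1-\mu)}$.
\item If $H=\GL_N(q)$ or $\GU_N(q)$, $\epsilon>0$, and $N\ge N_0(\epsilon)$, then $|\chi(g)|\le\chi(1)^{1-(1-\epsilon)\mu}$.
\end{enumerate}
\end{theorema}

The uniform bound of Larsen and Tiep \cite[Theorem 5.5]{LT3} says that
\begin{equation}\label{uniform}
|\chi(g)|\le\chi(1)^{1-\sigma\,\supp(g)/N}\qquad(g\in G',\ \chi\in\Irr(G'))
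\end{equation}
for large $N$, with a very small absolute constant $\sigma>0$. Parts (i) and (iii) replace $\sigma$ by $1-o(1)$, which is best possible by the case $j=1$ of Theorem~\ref{A}. The sharp exponents of \cite{BLST} come with a factor depending on the rank, and so serve mainly for large $q$. Part (ii) is a quantitative form of \cite[Theorem 1.3]{GLT2} for these groups.

\smallskip
Our application concerns Thompson's conjecture, that every non-abelian finite simple group is the square of a conjugacy class. It was proved for large groups in \cite{LT,LT3}, and the remaining cases are treated in the recent preprint of Liao, Wang and Zhang \cite{LWZ}. Shalev \cite[Conjecture 10.3]{Sha} proposed that in a simple group $L$ \emph{every} class $C$ with $|C|\ge|L|^{1-\epsilon}$ satisfies $C^2\supseteq L\smallsetminus\{1\}$. For alternating groups see \cite{KLMS}. Sheinfeld \cite{She} showed that for linear groups the statement needs three repairs: $C^2$ must be replaced by $CC^{-1}$, elements of support $1$ can be missed, and so can elements of support linear in $N$ whose primary eigenvalue is not $1$. He proved the repaired statement for $\PSL_N(2)$, and for cyclic primary classes of $\mathrm{PGL}_N(q)$. We treat all classical groups over all finite fields.

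\begin{theorema}\label{D}
There are absolute constants $K$ and $\epsilon>0$ such that the following statements hold.
\begin{enumerate}[\rm(i)]
\item If $x,y,g\in G'$ and $\supp(g)\ge K(e(x)+e(y))$, then the number of pairs in $x^{G'}\times y^{G'}$ with product $g$ is $(1+\rho)|x^{G'}||y^{G'}|/|G'|$, where $|\rho|\le q^{-\supp(g)/K}$.
\item If $C$ is a conjugacy class of $G'$ with $|C|\ge|G'|^{1-\epsilon}$, then $CC^{-1}$ contains every element of $G'$ of support at least $K$ whose primary eigenvalue, if it has one, is $1$.
\end{enumerate}
\end{theorema}

If $G'$ contains all the scalars of $G$, as for symplectic groups and for orthogonal groups in characteristic $2$, the condition on the eigenvalue disappears in the simple quotient. Part (i) extends \cite[Theorem 1]{LTT}, which concerns regular semisimple classes whose characteristic polynomial has boundedly many irreducible factors.

Two questions remain open. We do not prove Theorem~\ref{C}(iii) for symplectic and orthogonal groups; the missing case is where both $\mu$ and $\log\chi(1)/\log|G|$ stay away from $0$. Nor do we find the least support allowed in Theorem~\ref{D}(ii), which Sheinfeld showed to be $2$ for $\PSL_N(2)$.

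\smallskip
As in \cite{GLT1,LT}, we compute character values using a dual pair $G\times S$. The condition $j=O(\sqrt N)$ in \cite{LT} comes from crude bounds for a sum over $S$ and for constituents of lower level. We order the sum by $\rank(s-1)$, and we remove the lower constituents by an exact inversion formula. We prove that formula without Lusztig's parametrization, which is why characteristic $2$ causes no trouble. Sections 2--4 carry this out. Section 5 proves Theorem~\ref{C}; it takes from \cite{LT3} the idea of bounding characters through a random walk. Section 6 proves Theorem~\ref{D}, using Sheinfeld's device of cancelling blocks.

Implied constants are absolute. We use one symbol for a representation and its character, and $\circ$ denotes the Harish-Chandra product for general linear groups. Let $b_{\nu,i}(g)$ be the number of Jordan blocks of $g$ with eigenvalue $\nu$ and size at least $i$. These numbers sum to $N$, their maximum is $e(g)$, and
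\begin{equation}\label{jordan}
d(g\otimes s)=\sum_{\nu,i}b_{\nu,i}(g)\,b_{\nu^{-1},i}(s).
\end{equation}

\section{Weil representations in all characteristics}

In this section we collect the properties of dual pairs that we need. Let $W$ be an $r$-dimensional space over $\E$, with full isometry group $S$, as in the table. Forms are non-degenerate, and quadratic forms have non-degenerate polar form.
$$\begin{array}{c|cccc}
G&\GL_N&\GU_N&\Sp_N&\GO_N\\\hline
S&\GL_r&\GU_r&\GO_r&\Sp_r\\
u&q&q&\sqrt q&\sqrt q\\
\delta&0&0&-1&1
\end{array}$$
Thus $|S|\asymp u^{r(r+\delta)}$ and $|G|\asymp u^{N(N-\delta)}$. We write $W^-$ for $W$ with its form negated. Let $\xi$ be the quadratic character of $\F_q^\times$ if $V$ is orthogonal of odd dimension, and the trivial character of $\E^\times$ otherwise.

\begin{prop}\label{weil}
There are representations $\omega_W$ of $G\times S$ with the following properties. In {\rm(ii)} and {\rm(iii)}, $G$ is not linear.
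\begin{enumerate}[\rm(i)]
\item $|\omega_W(g,s)|\le u^{d(g\otimes s)}$. As $W$ varies, the restrictions $\Theta=\omega_W|_G$ are exactly the products of basic Weil characters, and $|\Theta(g)|=u^{r\,d(g)}$.
\item $\omega_{W^-}=\overline{\omega_W}$, and $\omega_{W_1\perp W_2}$ restricts to $\omega_{W_1}\otimes\omega_{W_2}$.
\item Suppose $Y\subset W$ is totally singular of dimension $l=r/2$, with stabilizer $P=U\rtimes\GL(Y)$. Then $\omega_W$ has a basis $(\phi_\vv)_{\vv\in V^l}$, permuted naturally by $G$, and by $\GL(Y)$ up to the scalar $\xi\circ\det$. The group $U$ acts on $\phi_\vv$ by a linear character, and two tuples give the same character exactly when they pull the form of $V$ back to the same form on $\E^l$; the zero form gives the trivial character. For $0\le i\le l$, some element of $S$ sends $\phi_0$ to a multiple of $\sum_{\vv\in V^i\times0}\phi_\vv$. The same holds with the roles of $V$ and $W$ exchanged.
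\end{enumerate}
\end{prop}

\begin{proof}
In the linear case take the permutation representation on $V\otimes W$. In the unitary case restrict the Weil representation $\zeta$ of $\GU(V\otimes W)$. For $q$ odd, restrict a Weil representation of $\Sp(V\otimes W)$ and twist the orthogonal factor by the quadratic character of the determinant, raised to half the dimension of the symplectic space. In these cases the assertions are the standard facts on Weil representations and their Schr\"odinger models \cite{Ge}.

It remains to treat symplectic--orthogonal pairs with $q$ even. Representations of this kind appear, for example, in \cite{NRS}; we give a construction. Among $V$ and $W$, let $A$ be the quadratic space, with form $Q$ and polar form $B$, and let $A'$ be the symplectic space. Choose a bilinear form $\beta$ on $A$ with $\beta(a,a)=Q(a)$. Let $\mathcal H$ be the central extension of $A\otimes A'$ by $\F_q$ with cocycle $\beta\otimes\langle\,,\rangle$. Write $\zz(c)$ for its central elements and $[a,a']=(a\otimes a',0)$. Then
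\begin{gather*}
[ca,a']=[a,ca'],\qquad [a,a'][b,a']=[a+b,a'],\qquad [a,a'][a,b']=[a,a'+b']\,\zz(Q(a)\langle a',b'\rangle),\\
[a,a'][b,b']=[b,b'][a,a']\,\zz(B(a,b)\langle a',b'\rangle).
\end{gather*}
With the additivity and centrality of $\zz$, these relations present $\mathcal H$, since modulo $\zz(\F_q)$ they present $A\otimes A'$. They do not involve $\beta$, so $G\times S$ acts on $\mathcal H$.

Fix a non-trivial character $\psi$ of $\F_q$. The unique irreducible representation of $\mathcal H$ with central character $\psi$ carries a projective unitary action of $G\times S$. Its endomorphism algebra has a basis indexed by $A\otimes A'$, on which $(g,s)$ acts monomially with $q^{d(g\otimes s)}$ fixed indices. This gives the inequality in (i). If $Y$ is totally singular of half dimension in $A$ or in $A'$, the symbols with an entry in $Y$ generate an abelian subgroup meeting $\zz(\F_q)$ trivially. Its fixed space is a line $\C\phi_Y$, and $G\times S$ permutes these lines as it permutes the subspaces $Y$.

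If $\dim A'\ge8$, then $\Sp(A')$ is perfect with trivial Schur multiplier, so its action has a unique linearization. We linearize the action of $\GO(A)$ by making it fix $\phi_Y$ for a Lagrangian $Y\subset A'$. The two actions commute because $\Sp(A')$ is perfect, so the choice of $Y$ is immaterial. An orthogonal decomposition of $A$ or $A'$ makes $\mathcal H$ a central product and the representation a tensor product. For $\dim A'<8$, add a large summand to $A'$ and take the action on the first tensor factor. Uniqueness of the normalizations shows that the result is independent of the summand and multiplicative in both spaces. As $\psi$ is real, it is also invariant under complex conjugation. This proves (ii).

In (iii), $G\times P$ acts on $\phi_Y$ by a real linear character. It is trivial on $G$, by the normalization or by perfectness after enlarging $V$. After enlarging $W$, we see that on $P$ it factors through $\det:P\to\F_q^\times$, and this group has odd order. So the character is trivial. Choose dual bases $y_i$, $y_i^*$ of $Y$ and of a totally singular complement, and set $\phi_\vv=\prod_i[v_i,y_i^*]\,\phi_Y$, with the entries of each symbol in the appropriate order. These vectors form a basis permuted by $G\times\GL(Y)$. By the relations, the element $y_i^*\mapsto y_i^*+\sum_kb_{ik}y_k$ of $U$ multiplies $\phi_\vv$ by
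$$\psi\Bigl(\sum_ib_{ii}Q(v_i)+\sum_{i<k}b_{ik}B(v_i,v_k)\Bigr)\quad\text{or}\quad\psi\Bigl(\sum_{i<k}b_{ik}\langle v_i,v_k\rangle\Bigr).$$
Here $b$ runs over symmetric matrices if $V=A$, and over alternating matrices if $V=A'$. Finally, $\sum_{\vv\in V^i\times0}\phi_\vv$ spans the line attached to $\langle y_1^*,\dots,y_i^*,y_{i+1},\dots,y_l\rangle$, which is $S$-conjugate to $Y$. This proves (iii).

Hence a hyperbolic plane $W$ gives $\Theta=\tau$. For an anisotropic plane, identify $W$ with $\F_{q^2}$ and its norm form, and let $h(v\otimes w,v'\otimes w')=\langle v,v'\rangle w\bar w'$, a Hermitian form on $V\otimes\F_{q^2}$. Its Heisenberg group consists of the pairs $(x,a)$ with $a+\bar a=h(x,x)$, with cocycle $h$. Choose $c$ with $c+\bar c=1$ and take $\beta(w,w')=\mathrm{Tr}(cw\bar w')$. Then $(x,a)\mapsto(x,\mathrm{Tr}(ca))$ is an $\Sp(V)$-equivariant isomorphism onto $\mathcal H$. So $\Theta=\zeta$ by \cite{Ge} and uniqueness of the linearization. Now (ii) completes the proof of (i).
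\end{proof}

\section{The Howe correspondence in the stable range}

Throughout this section $r$ is \emph{stable}: $V$ has Witt index at least $r$, or $N\ge2r$ in the linear case. For symplectic--orthogonal pairs with $q$ odd, the decomposition below is that of Gurevich--Howe \cite{GH1} and Kriz \cite{Kr}; see also \cite{AMR}. In the linear case it amounts to Pieri's rule and its inverse, cf.\ \cite{GLT1,She}. We use the doubling method \cite{PR}.

Let $S_{r'}$, $r'\le r$, run over the isometry groups of the spaces obtained from $W$ by removing hyperbolic planes, or over all $\GL_{r'}(q)$ in the linear case. Let $\mathcal R$ be the free abelian group with orthonormal basis $\bigsqcup_{r'}\Irr(S_{r'})$. Write $\omega_W=\sum_{\alpha\in\Irr(S)}D_\alpha\boxtimes\alpha$, so that
\begin{equation}\label{dual}
D_\alpha(g)=\frac1{|S|}\sum_{s\in S}\omega_W(g,s)\bar\alpha(s).
\end{equation}
Doing the same for each $S_{r'}$ gives a linear map $D$ from $\mathcal R$ to the virtual characters of $G$.

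The group $S_{r'}$ has Levi subgroups $\GL_k(\E)\times S_{r'-2k}$, or $\GL_k(q)\times S_{r'-k}$ in the linear case. For $\alpha\in\Irr(S_{r'})$ and $\pi\in\Irr(\GL_k(\E))$, let $\alpha[\pi]$ be the character of the second factor on the multiplicity space of $\pi\otimes(\xi\circ\det)$ in the Harish-Chandra restriction of $\alpha$. It is $0$ if there is no such Levi subgroup. Extending linearly, we have $\alpha[\pi][\pi']=\alpha[\pi\circ\pi']$ by transitivity. Define
$$J_0\alpha=\sum_{k\ge0}\alpha[1_{\GL_k}],$$
and let $J=J_0^2$ in the linear case and $J=J_0$ otherwise. The Steinberg characters satisfy $\sum_k(-1)^k\,\St_k\circ1_{\GL_{n-k}}=0$ for $n\ge1$, this being the identity $\sum(-1)^ke_kh_{n-k}=0$ for symmetric functions. Therefore
\begin{equation}\label{inverse}
J_0^{-1}\alpha=\sum_{k\ge0}(-1)^k\alpha[\St_k].
\end{equation}

\begin{prop}\label{isometry}
$[D_\alpha,D_\beta]_G=[J\alpha,J\beta]$ for all $\alpha,\beta\in\mathcal R$.
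\end{prop}

\begin{proof}
(a) Suppose $G$ is linear. For $\alpha\in\Irr(S_i)$ put $I\alpha=\alpha\circ1_{\GL_{N-i}}$. Splitting $V\otimes W$ according to the rank of a tensor gives $D=IJ_0$. The double cosets of the stabilizers of an $i$-space and an $i'$-space in $V$ are indexed by the dimension of the intersection, and every value up to $\min(i,i')$ occurs because $i+i'\le N$. So Mackey's formula gives $[I\alpha,I\beta]_G=[J_0\alpha,J_0\beta]$, as required.

\smallskip
(b) Otherwise, let $\alpha$ and $\beta$ be irreducible characters belonging to spaces $W_1$ and $W_2$ of the family. The space $\mathbb W=W_1\perp W_2^-$ is split, of dimension $2l\le2r$. Let $\mathbb S$ be its isometry group and $P$ the stabilizer of a totally singular $l$-space. We claim that
\begin{equation}\label{sw}
(\omega_{\mathbb W})^G\cong\Ind_P^{\mathbb S}(\xi\circ\det).
\end{equation}

Use Proposition~\ref{weil}(iii), and view $\vv$ as a map $\E^l\to V$. The $\mathbb S$-module generated by $\phi_0$ is a quotient of the right side of \eqref{sw}. It contains the sum of the $\phi_\vv$ over all $\vv$ vanishing on a given subspace, and hence over all $\vv$ with a given kernel. Projecting to eigenspaces of $U$, we get the sum over all $\vv$ with given kernel and given pulled-back form. By Witt's theorem these are the $G$-orbit sums, so $\phi_0$ generates the left side of \eqref{sw}. Since $V$ has Witt index at least $l$, every kernel and every form on the quotient occur, and the number of orbits is $\sum_i\binom li_{|\E|}u^{i(i+\delta)}$. This is also the number $[\mathbb S:P]$ of totally singular $l$-spaces, counted by their intersection with a fixed one. The claim follows.

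By Proposition~\ref{weil}(ii), $\alpha\boxtimes\bar\beta$ has multiplicity $[D_\alpha,D_\beta]_G$ on the left of \eqref{sw}. A totally singular $l$-space $L\subset\mathbb W$ is equivalent to the data of the totally singular subspaces $Y_i=L\cap W_i$ and an isometry $Y_1^\perp/Y_1\to Y_2^\perp/Y_2$. So the orbits of $S(W_1)\times S(W_2)$ are indexed by the common dimension of these quotients. The stabilizer of $L$ consists of the pairs $(p_1,p_2)$ which stabilize $Y_1$ and $Y_2$ and whose actions on the quotients correspond. On it, $\xi\circ\det$ equals $\xi(\det p_1|_{Y_1})\,\xi(\det p_2|_{Y_2})$, since $\xi$ is trivial unless the quotients are symplectic. Hence this orbit contributes $[\alpha[1_{\GL(Y_1)}],\beta[1_{\GL(Y_2)}]]$ to the multiplicity on the right. Summing over orbits gives $[J\alpha,J\beta]$.
\end{proof}

Put $a_t=t+1$ in the linear case. In the other cases, put $a_t=1$ for even $t$ and $a_t=0$ for odd $t$.

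\begin{thm}\label{howe}
The map $\eta=DJ^{-1}$ sends the basis of $\mathcal R$ injectively into $\Irr(G)$, and $\eta(\alpha)$ occurs in $D_\alpha$. If $\chi$ occurs in $\omega_W$ and has true level $j$ with $q^j=u^r$, then $\chi=\eta(\alpha)$ for some $\alpha\in\Irr(S)$. For each $\alpha\in\Irr(S)$,
\begin{equation}\label{expansion}
\eta(\alpha)=D_\alpha+\sum_{t\ge1}\pm D_{\alpha_t},
\end{equation}
where $\alpha_t$ is zero or a character of $S_{r-t}$, has degree at most $a_t\alpha(1)$, and has at most $q^{O(r)}$ irreducible constituents, counted with multiplicity.
\end{thm}

\begin{proof}
By Proposition~\ref{isometry}, $\eta$ is an isometry, and $[D_\alpha,\eta(\alpha)]_G=[J\alpha,\alpha]=1$ for irreducible $\alpha$. This proves the first statement. Since $D=\eta J$, every constituent of $\omega_W|_G$ is $\eta(\beta)$ for some $\beta\in\Irr(S_{r'})$. If $r'<r$, it occurs in a shorter product of basic Weil characters. This proves the second statement.

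By \eqref{inverse}, we have \eqref{expansion} with $\alpha_t=\sum_{k+k'=t}\alpha[\St_k][\St_{k'}]$ in the linear case, and with $\alpha_{2k}=\alpha[\St_k]$ otherwise. The degree bound follows.

For the last assertion, let $L$ be a standard Levi subgroup of a connected finite reductive group $M$, and let $w_L,w_M$ be the orders of their relative Weyl groups. Harish-Chandra induction and restriction between $L$ and $M$ have operator norm at most $(w_M/w_L)^{1/2}$. Indeed, by Mackey's formula and induction on $w_M$, the square of the norm is at most the sum over double cosets $\sum_xw_L/w_{L\cap{}^xL}=w_M/w_L$. For our Levi subgroups $w_M/w_L\le2^r$. Restricting first to a subgroup of index $2$ in the orthogonal case, we find that all multiplicities in $\alpha[\St_k]$ are at most $2^{r/2+1}$. Finally, $S_{r-t}$ has at most $q^{O(r)}$ irreducible characters \cite{FG}.
\end{proof}

\section{The optimal character estimate}

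In this section we prove Theorems \ref{A} and \ref{B}. Let $r\ge1$ be stable, let $q^j=u^r$, and let $\chi=\eta(\alpha)$ with $\alpha\in\Irr(S)$. Let $g\in G$ have $\rank(g-1)=m\ge0$. By \eqref{dual} and \eqref{expansion},
\begin{equation}\label{main}
\chi(g)=\frac{\alpha(1)\Theta(g)}{|S|}\bigl(1+X_1(g)+X_2(g)\bigr),
\end{equation}
where $X_1$ comes from the terms $s\ne1$ in $D_\alpha$, and $X_2$ comes from the $D_{\alpha_t}$. Put
$$\Sigma_r(g)=u^{-(N-m)r}\sum_{s\ne1}|\omega_W(g,s)|,\qquad f(z)=2z+3.5\sum_{k\ge2}z^k.$$
Then $|X_1(g)|\le\Sigma_r(g)$.

\begin{lem}\label{sigma}
If $m\ge1$, then $\Sigma_r(g)\le f(z)$ with $z=q^{-\Delta(m,j)}$. Also $\Sigma_r(1)\le f(z_0)$ with $z_0=u^{-(N-2r+1-\delta)}$.
\end{lem}

\begin{proof}
An isometry $s$ is determined by $\im(s-1)$ and its Wall form on that space \cite{Wa}. The symmetrization, antisymmetrization or associated quadratic form of the Wall form is prescribed. So at most $u^{k(k+\delta)}$ elements of $S$ have a given image of dimension $k$. Counting subspaces, or matrices of rank $k$ in the linear case, we get
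\begin{equation}\label{wall}
|\{s\in S:\rank(s-1)=k\}|\le c_k\,u^{k(2r-k+\delta)},\qquad c_k=\prod_{i=1}^k(1-q^{-i})^{-1}.
\end{equation}
Here $c_1\le2$ and $c_k<3.5$. For such $s$, \eqref{jordan} gives $d(g\otimes s)\le(N-m)(r-k)+mk$. Hence these elements contribute at most
$$c_k\,u^{-k(N-2m-2r+k-\delta)}$$
to $\Sigma_r(g)$. For $m=0$ this is at most $c_kz_0^k$. For $m\ge1$ it is at most $c_kz^k$, unless $k=1$ and $G$ is linear or unitary.

In that case, sort the elements $s$ by their determinant $\nu$. We have $d(g\otimes s)=(N-m)(r-1)+b(\nu)$, where $b(1)=b_{1,2}(g)$ and $b(\nu)=b_{\nu^{-1},1}(g)$ for $\nu\ne1$. Thus $\sum_\nu b(\nu)\le m$. In the linear case each of the $q-1$ values of $\nu$ occurs at most $q^{2r-1}/(q-1)$ times, and $\sum_\nu q^{b(\nu)}\le q^m+q-2$. In the unitary case each of the $q+1$ values occurs at most $q^{2r-2}$ times, and $\sum_\nu q^{b(\nu)}\le q^m+q$. In both cases the contribution is at most $2q^{2r-2+m}q^{-(N-m)}=2z$.
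\end{proof}

The order formulas give $|S_r|/|S_{r-t}|\le\kappa u^{t(2r-t+\delta)}$, with $\kappa=1$ in the linear case and $\kappa=2$ otherwise. By \eqref{dual},
$$|D_{\alpha_t}(g)|\le a_t\alpha(1)\bigl(1+\Sigma_{r-t}(g)\bigr)\frac{u^{(N-m)(r-t)}}{|S_{r-t}|}.$$
Therefore
\begin{equation}\label{X2}
|X_2(g)|\le\max_{t\ge1}\bigl(1+\Sigma_{r-t}(g)\bigr)\cdot\kappa\sum_{t\ge1}a_ty^t,\qquad y=u^{-(N-m-2r+1-\delta)}.
\end{equation}
At the identity $y=z_0$. For $m\ge1$ we have
\begin{equation}\label{yz}
y\le zu^{1-m},\qquad z_0\le zq^{-m},
\end{equation}
and replacing $r$ by $r-t$ divides $z$ by at least $4$.

\begin{proof}[Proof of Theorem~\ref{A}]
Multiplying $g$ by a scalar, we may assume $\lambda=1$. Choose $W$ with $\omega_W|_G=\Theta$. Since $\Delta>0$, $r$ is stable, and $\chi=\eta(\alpha)$ by Theorem~\ref{howe}.

As $z\le1/32$, we have $f(z)\le2.12z$. The quantity $\kappa\sum a_tz^t$ is at most $2.1z$ in the linear case and at most $0.063z$ otherwise. By Lemma~\ref{sigma} and \eqref{X2}, $X=X_1+X_2$ satisfies $|X(g)|\le cz$, with $c=4.4$ in the linear case and $c=2.2$ otherwise. In the same way $|X(1)|\le cz_0\le cz/2$. By \eqref{main},
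$$\Bigl|\frac{\chi(g)}{\chi(1)}\cdot\frac{\Theta(1)}{\Theta(g)}-1\Bigr|=\Bigl|\frac{X(g)-X(1)}{1+X(1)}\Bigr|\le\frac{3cz/2}{1-c/64}\le c_Gz.$$
Since $|\Theta(g)|/\Theta(1)=q^{-mj}$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Choose $W$ with $u^r=q^j$, of plus type if it is orthogonal, and let $\chi=\eta(1_S)$. Its true level is some $j'\le j$. The proof of Theorem~\ref{A} used only that $\chi$ has the form $\eta(\alpha)$. So at an element $g_1$ with $\rank(g_1-1)=1$, the ratio $|\chi(g_1)|/\chi(1)$ is within a factor $1+O(q^{1-m})$ of both $q^{-j}$ and $q^{-j'}$. For large $m_0$ this forces $j'=j$.

Take $g_0\in\GL_{N/2}(\E)$ with $\rank(g_0-1)=m/2$. We require $g_0^2=1$ if $G$ is symplectic and $q$ is odd, and $(g_0-1)^2=0$ otherwise. Let $g$ be the corresponding element of the Levi subgroup $\GL_{N/2}(\E)$ of $G$, or $g_0\oplus g_0$ in the linear case. By Proposition~\ref{weil}(iii), with $V$ and $W$ exchanged, or directly in the linear case,
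$$\omega_W(g,s)=u^{d(g\otimes s)}>0\qquad\text{for all }s\in S.$$
In particular $\gamma=1$.

If $s$ is a transvection, or a reflection when $S$ is orthogonal, then $d(g\otimes s)=(N-m)(r-1)+m$. There are at least $u^{2r}/2$ such elements if $S$ is symplectic, and at least $u^{2r-2}/2$ otherwise. Hence $X_1(g)\ge z/2$. Since $z\le1$, Lemma~\ref{sigma}, \eqref{X2} and \eqref{yz} show that $X_2(g)$ and $X(1)$ are $O(zu^{-m})$. For large $m_0$, \eqref{main} now gives $q^{mj}\chi(g)/\chi(1)\ge1+z/4$.
\end{proof}

\section{Level, degree, and uniform character bounds}

Let $G'\le H\le G$. Parts (i) and (ii) of Theorem~\ref{C} are trivial for $N\le K$, so we assume that $N$ is large. We use the following consequence of \cite[Theorem 1.3]{GLT1} and \cite[Theorem 1.5]{GLT2}: there is an absolute $c_0>0$ such that each $\varphi\in\Irr(G')$ occurs in a product $\Theta$ of basic Weil characters with $\Theta(1)^{c_0}\le\varphi(1)$.

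\begin{lem}\label{low}
Let $0<\theta\le1/10$, and let $N$ be large in terms of $\theta$. Suppose $\chi\in\Irr(H)$ has degree at most $q^{c_0\theta N^2}$. Then $\chi$ is a linear character times the restriction of a character of $G$ of true level $j\le\theta N$. Moreover,
$$q^{(1-3\theta)Nj}\le\chi(1)\le q^{Nj},\qquad|\chi(g)|\le q^{(e(g)+O(1))j}\quad\text{for all }g\in H.$$
\end{lem}

\begin{proof}
A constituent $\varphi$ of $\chi|_{G'}$ occurs in some $\Theta=\omega_W|_G$ with $r\le2\theta N$ and $\Theta(1)\le q^{\theta N^2}$. The character $\Theta\bar\Theta$ is the permutation character on $V^r$, or on $V^{2r}$ in the linear case. The stabilizer of any such tuple maps onto $G/G'$. So $[\Theta,\Theta]_G=[\Theta,\Theta]_{G'}$, and every constituent of $\Theta$ is irreducible over $G'$. Gallagher's theorem gives the first assertion.

We may now assume that $j>0$ and $\chi=\eta(\alpha)|_H$ with $u^r=q^j$. By \eqref{main} at $g=1$, we have $\chi(1)\ge q^{Nj}/2|S|\ge q^{(N-r-O(1))j}$, which gives the degree bounds. By \eqref{jordan}, $d(g\otimes s)\le e(g)r$. So \eqref{dual} and the Cauchy--Schwarz inequality give $|D_\beta(g)|\le u^{e(g)r}$ for every basis element $\beta$ of $\mathcal R$. The last bound follows from Theorem~\ref{howe}.
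\end{proof}

For characters of large degree we follow the dimension of the fixed space along a random walk.

\begin{lem}\label{step}
Let $g,h\in G$, with $\rank(g-1)=m\ge1$ and $d(h)=n$, and let $g'$ be a uniformly random $G$-conjugate of $g$. Then $|d(g'h)-n|\le m$, and
$$\Pr\bigl(d(g'h)=n+i\bigr)\le u^{-(m+i)n+O(m^2)}.$$
\end{lem}

\begin{proof}
The first claim is clear. Let $k=\dim\bigl(\im(g'-1)\cap\im(h-1)\bigr)$, and define $k'$ in the same way on the dual space; $k'=k$ unless $G$ is linear. The common fixed space of $g'$ and $h$ has dimension $n-m+k'$. It is the kernel of the map
$$\ker(g'h-1)\to\im(g'-1)\cap\im(h-1),\qquad v\mapsto hv-v=g'^{-1}v-v.$$
So $d(g'h)=n+i$ forces $k+k'\ge m+i$. As $k,k'\le m$, it suffices to show that a given pair $(k,k')$ has probability at most $u^{-(k+k')n+O(m^2)}$.

Suppose $G$ is not linear. There are $u^{O(m^2)}$ independent $k$-tuples $\vv$ in $\im(g-1)$. Each element $a$ of the stabilizer of $\vv$ has $\im(a-1)\subseteq\vv^\perp$. By the count leading to \eqref{wall}, the stabilizer has order $O(u^{(N-k)(N-k-\delta)})$. So the orbit of $\vv$ has at least $u^{2kN-O(m^2)}$ elements, and at most $u^{2k(N-n)}$ of them lie in $\im(h-1)$. This gives the bound.

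If $G$ is linear, argue in the same way with $k$ independent vectors and $k'$ independent covectors. Their stabilizer has order at most $q^{(N-k)(N-k')}$, and at most $q^{(k+k')(N-n)}$ members of their orbit lie in the two images of $h-1$.
\end{proof}

\begin{prop}\label{high}
If $g\in H$ has support $m\le N/4$ and $\chi\in\Irr(H)$, then $|\chi(g)|\le q^{O(m^2)}\chi(1)^{1-m/N}$.
\end{prop}

\begin{proof}
Assume $m\ge1$. The element $g$ acts as a scalar on a non-degenerate direct summand of codimension at most $2m$. Hence $C_G(g)G'=G$ and $g^H=g^G$. Let $t=\lfloor N/m\rfloor$, and let $p$ be the probability that a product of $t$ random conjugates of $g$ and $t$ random conjugates of $g^{-1}$ is $1$. The Frobenius formula gives
$$\sum_{\chi\in\Irr(H)}\chi(1)^2\Bigl|\frac{\chi(g)}{\chi(1)}\Bigr|^{2t}=|H|\,p.$$

In computing $p$ we may divide $g$ by its primary eigenvalue. Let $n_i$ be the dimension of the fixed space of the product of the last $i$ factors. If the whole product is $1$, then $n_0=n_{2t}=N$ and $n_i\ge N-m\min(i,2t-i)$. So
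$$m\sum_{i<2t}n_i\ge2tmN-t^2m^2\ge N^2-m^2,\qquad\sum_{i<2t}(n_{i+1}-n_i)n_i=-\frac12\sum_{i<2t}(n_{i+1}-n_i)^2\ge-tm^2.$$
By Lemma~\ref{step}, each such sequence $(n_i)$ has probability at most $u^{-N^2+O(mN)}$. There are at most $(2m+1)^{2t}\le9^N$ sequences, and $|H|\le u^{N^2+O(N)}$. Thus $|H|\,p\le q^{O(mN)}$. Keeping one term of the sum, we get $|\chi(g)|/\chi(1)\le q^{O(m^2)}\chi(1)^{-1/t}$, and $1/t\ge m/N$.
\end{proof}

The next lemma is in the spirit of \cite{BLST}; what matters here is the size of the constant.

\begin{lem}\label{typeA}
If $G$ is linear or unitary, $g\in G$ and $\chi\in\Irr(G)$, then $|\chi(g)|\le N^{O(N)}\chi(1)^{e(g)/N}$.
\end{lem}

\begin{proof}
(a) Let $\mathcal F$ be the variety of flags in $\overline\F_q^N$ with successive quotients of dimensions $n_1,n_2,\dots$, and let $\mathcal F^g$ be the set of flags fixed by $g$. We claim that
\begin{equation}\label{flags}
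\dim\mathcal F^g\le\frac{e(g)}N\dim\mathcal F.
\end{equation}
Write $b_\iota$ for the non-zero numbers $b_{\nu,i}(g)$. The invariant subspaces on which $g$ has given invariants $b'_\iota\le b_\iota$ form a variety of dimension $\sum b'_\iota(b_\iota-b'_\iota)$, as one sees by counting injective homomorphisms modulo automorphisms. Prescribe the invariants on each member of the flag, and let $a_{\iota k}\ge0$ be their increments, so that $\sum_ka_{\iota k}=b_\iota$ and $\sum_\iota a_{\iota k}=n_k$. The resulting stratum of $\mathcal F^g$ has dimension
$$\frac12\sum_\iota\Bigl(b_\iota^2-\sum_ka_{\iota k}^2\Bigr)\le\frac{e(g)}2\sum_\iota\Bigl(b_\iota-\sum_k\frac{a_{\iota k}^2}{b_\iota}\Bigr)\le\frac{e(g)}2\Bigl(N-\sum_k\frac{n_k^2}N\Bigr),$$
by Cauchy--Schwarz. This is \eqref{flags}.

\smallskip
(b) Up to sign, $\chi$ is Lusztig induced from a linear character times a unipotent character of a product of groups $\GL_a(q^b)$ and $\GU_a(q^b)$ \cite{FS}. List the parts of the partitions labelling the unipotent character, each repeated $b$ times, as $\ell_1,\ell_2,\dots$, and put $M=(N^2-\sum\ell_k^2)/2$. The hook formula gives $\chi(1)\ge4^{-N}q^M$. By the Jacobi--Trudi identity, $\chi$ is a signed sum of at most $N!$ virtual characters $R_L^G(\vartheta)$, with $\vartheta$ linear and trivial on unipotent elements. Only partitions dominating the given ones occur, so the flag variety $\mathcal F$ of the type of $L$ has dimension at most $M$.

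Let $g=sv$ be the Jordan decomposition. The character formula \cite[\S10.1]{DM} writes $R_L^G(\vartheta)(g)$ as a sum of at most $N!$ terms, each a root of unity times $R_{L'}^{C_G(s)}(1)(v)$, where $L'$ is the centralizer of $s$ in a conjugate of $L$. This value is an average of Green functions over a coset of the Weyl group of $L'$. By \cite{HS,Ka}, it is therefore a trace on the invariants of that Weyl group in the cohomology of the Springer fibre of $v$. The operator concerned has eigenvalues of absolute value $q^i$ in degree $2i$, and there is no odd cohomology. The space of invariants has dimension at most $N!$. By \cite{BM} it is the cohomology of the variety of $v$-fixed flags of type $L'$ for the centralizer of $s$, and this variety embeds in $\mathcal F^g$. So \eqref{flags} gives $|\chi(g)|\le(N!)^3q^{Me(g)/N}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
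We may assume $\chi(1)>1$. For (i) and (ii), take $\theta=1/10$ and $c=c_0\theta$.

(i) We may assume $0<\mu\le1/K\le1/10$. If $\chi(1)>q^{cN^2}$, the factor $q^{O(m^2)}$ in Proposition~\ref{high} is $\chi(1)^{O(\mu^2)}$. Otherwise Lemma~\ref{low} applies, with $j\ge1/2$ and $\Delta\ge N/5$. For large $K$, Theorem~\ref{A} gives
$$\frac{|\chi(g)|}{\chi(1)}\le(1+8\cdot2^{-N/5})q^{-mj}\le(q^{Nj})^{-\mu+K\mu^2}\le\chi(1)^{-\mu+K\mu^2}.$$

(ii) If $\chi(1)\le q^{cN^2}$, use Lemma~\ref{low} and $e(g)\ge1$. Otherwise use $|\chi(g)|^2\le|C_G(g)|\le q^{2e(g)N}$, which holds because the algebra commuting with $g$ has dimension $\sum b_{\nu,i}(g)^2\le e(g)N$.

(iii) By (i) we may assume $\mu\ge\epsilon/K$. It then suffices to show that $|\chi(g)|\le\chi(1)^{1-\mu+\epsilon^2/K}$. Choose $\theta$ small in terms of $\epsilon^2/K$. For large $N$, the bound follows from Lemma~\ref{low} if $\chi(1)\le q^{c_0\theta N^2}$, and from Lemma~\ref{typeA} otherwise.
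\end{proof}

\section{The robust Thompson conjecture for classical groups}

We first prove Theorem~\ref{D}(i) in a slightly more general form, which is needed for (ii).

\begin{prop}\label{count}
There is an absolute constant $K_1$ such that Theorem~{\rm\ref{D}(i)} holds with $K=K_1$ for all $x\in G$, $y\in x^{-1}G'$ and $g\in G'$.
\end{prop}

\begin{proof}
Let $m=\supp(g)$. Since $N>m\ge2K_1$, we may assume that $N$ is large. Let $H=G'\langle x\rangle=G'\langle y\rangle$, so that $x^H=x^{G'}$ and $y^H=y^{G'}$. The characters of $H/G'$ contribute $[H:G']$ to the sum in \eqref{frob}. Any character of $H$ not vanishing at $x$ is irreducible over $G'$, and each $\varphi\in\Irr(G')$ has at most $[H:G']$ extensions to $H$. Apply Theorem~\ref{C}(ii) to $x$ and $y$, and \eqref{uniform} to $g$. For large $K_1$ we obtain
$$|\rho|\le\sum_{1\ne\varphi\in\Irr(G')}\varphi(1)^{-A/N},\qquad A=\sigma m/2.$$

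Use Lemma~\ref{low} with $\theta=1/10$ and $c=c_0\theta$. Each $\varphi\ne1$ of degree at most $q^{cN^2}$ is the restriction of a character of true level $j\ge1/2$, and has degree at least $q^{Nj/2}$. By Theorem~\ref{howe} and \cite{FG}, there are at most $q^{O(j)}$ of these for each $j$, and at most $q^{O(N)}$ other characters. Hence
$$|\rho|\le\sum_{j\in\{1/2,1,3/2,\dots\}}q^{(O(1)-A/2)j}+q^{(O(1)-cA)N}\le q^{-A/8}\le q^{-m/K_1}$$
when $K_1$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}{\rm(ii)}]
Let $x\in C$, and let $g$ be as in the statement, of support $m\ge K$. The formulas for centralizer orders \cite{Wa,LS} give $|C_G(x)|\ge u^{e(x)^2-O(N)}$. Taking $\epsilon$ small and $K\ge4K_1$ large, we therefore have
$$e(x)\le N/80K_1.$$
If $m\ge2K_1e(x)$, then $g\in CC^{-1}$ by Proposition~\ref{count}. So assume $m<2K_1e(x)$. Then $m<N/40$, so $g$ has primary eigenvalue $1$ and $g^G=g^{G'}$.

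Write $V$ as an orthogonal sum of orthogonally indecomposable $x$-modules, or as a direct sum of indecomposable modules in the linear case. On each summand the eigenspaces of $x$ have dimension at most $2$, and any two summands have equal or disjoint spectra \cite{Wa,LS}. At most $e(x)$ summands share a spectrum. Let $k=\lfloor m/4K_1\rfloor$, so that $m/8K_1\le k\le e(x)$. For each spectrum select the $k$ largest summands, or all of them if there are fewer than $k$. Let $V_1$ be the sum of the selected summands, with isometry group $G_1$, and write $x=\mathrm{diag}(x_1,x_2)$ accordingly. Then
$$\dim V_1\ge\frac{kN}{e(x)}\ge10m,\qquad e(x_1)\le2k\le\frac m{2K_1}.$$

The element $g$ is trivial on the complement of a non-degenerate summand of dimension at most $2m$, and this summand embeds isometrically in $V_1$. By Witt's theorem we may assume that $g=\mathrm{diag}(g_1,\mathrm{Id})$, where $g_1\in G_1\cap G'=G_1'$ has support $m$. Proposition~\ref{count}, applied to $x_1$, $x_1^{-1}$ and $g_1$, gives $a,b\in G_1'$ with $g_1=x_1^a(x_1^b)^{-1}$. Viewing $a$ and $b$ in $G'$, we conclude that $g=x^a(x^b)^{-1}\in CC^{-1}$.
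\end{proof}

\begin{thebibliography}{KLMS}
\bibitem[AMR]{AMR} A.-M. Aubert, J. Michel, and R. Rouquier, Correspondance de Howe pour les groupes r\'eductifs sur les corps finis, \emph{Duke Math. J.} \textbf{83} (1996).
\bibitem[BLST]{BLST} R. Bezrukavnikov, M. W. Liebeck, A. Shalev, and P. H. Tiep, Character bounds for finite groups of Lie type, \emph{Acta Math.} \textbf{221} (2018).
\bibitem[BM]{BM} W. Borho and R. MacPherson, Partial resolutions of nilpotent varieties, \emph{Ast\'erisque} \textbf{101--102} (1983).
\bibitem[DM]{DM} F. Digne and J. Michel, \emph{Representations of Finite Groups of Lie Type}, 2nd ed., Cambridge Univ. Press, 2020.
\bibitem[FS]{FS} P. Fong and B. Srinivasan, The blocks of finite general linear and unitary groups, \emph{Invent. Math.} \textbf{69} (1982).
\bibitem[FG]{FG} J. Fulman and R. M. Guralnick, Bounds on the number and sizes of conjugacy classes in finite Chevalley groups with applications to derangements, \emph{Trans. Amer. Math. Soc.} \textbf{364} (2012).
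\bibitem[Ge]{Ge} P. G\'erardin, Weil representations associated to finite fields, \emph{J. Algebra} \textbf{46} (1977).
\bibitem[GLT1]{GLT1} R. M. Guralnick, M. Larsen, and P. H. Tiep, Character levels and character bounds, \emph{Forum Math. Pi} \textbf{8} (2020).
\bibitem[GLT2]{GLT2} R. M. Guralnick, M. Larsen, and P. H. Tiep, Character levels and character bounds. II, arXiv:1904.08070.
\bibitem[GH1]{GH1} S. Gurevich and R. Howe, Rank and duality in representation theory, arXiv:2105.11027.
\bibitem[GH2]{GH2} S. Gurevich and R. Howe, Harmonic analysis on $\GL_n$ over finite fields, arXiv:2105.12369.
\bibitem[HS]{HS} R. Hotta and T. A. Springer, A specialization theorem for certain Weyl group representations and an application to the Green polynomials of unitary groups, \emph{Invent. Math.} \textbf{41} (1977).
\bibitem[Ka]{Ka} N. Kawanaka, Generalized Gelfand--Graev representations and Ennola duality, \emph{Adv. Stud. Pure Math.} \textbf{6} (1985).
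\bibitem[KLMS]{KLMS} N. Keller, N. Lifshitz, A. Marmor, and O. Sheinfeld, The robust Thompson's conjecture for alternating groups, arXiv:2609.31453.
\bibitem[Kr]{Kr} S. Kriz, Howe duality over finite fields I: The two stable ranges, arXiv:2412.15346.
\bibitem[LTT]{LTT} M. Larsen, J. Taylor, and P. H. Tiep, Character bounds for regular semisimple elements and asymptotic results on Thompson's conjecture, arXiv:2204.09262.
\bibitem[LT1]{LT} M. Larsen and P. H. Tiep, Character estimates for finite classical groups and the asymptotic Thompson Conjecture, arXiv:2403.09047.
\bibitem[LT2]{LT3} M. Larsen and P. H. Tiep, Uniform character bounds for finite classical groups, \emph{Ann. of Math.} \textbf{200} (2024).
\bibitem[LWZ]{LWZ} J. Liao, L. Wang, and J. Zhang, Thompson's conjecture for finite simple groups of Lie type over small fields, arXiv:2608.17891.
\bibitem[LS]{LS} M. W. Liebeck and G. M. Seitz, \emph{Unipotent and Nilpotent Classes in Simple Algebraic Groups and Lie Algebras}, Amer. Math. Soc., 2012.
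\bibitem[NRS]{NRS} G. Nebe, E. M. Rains, and N. J. A. Sloane, \emph{Self-Dual Codes and Invariant Theory}, Springer, 2006.
\bibitem[PR]{PR} I. Piatetski-Shapiro and S. Rallis, $L$-functions for the classical groups, in Lecture Notes in Math. \textbf{1254}, Springer, 1987.
\bibitem[Sha]{Sha} A. Shalev, Word maps, conjugacy classes, and a noncommutative Waring-type theorem, \emph{Ann. of Math.} \textbf{170} (2009).
\bibitem[She]{She} O. Sheinfeld, On Shalev's quantitative version of Thompson's conjecture, arXiv:2609.22004.
\bibitem[Wa]{Wa} G. E. Wall, On the conjugacy classes in the unitary, symplectic and orthogonal groups, \emph{J. Austral. Math. Soc.} \textbf{3} (1963).
\end{thebibliography}
\end{document}
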